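\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newtheorem{corr}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title{Stable uniformization of complex projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

By the theorem of Poincar\'e and Koebe every smooth projective curve is the quotient of a plane domain by a discontinuous group. Thus an algebraic relation between two variables can be solved in single valued automorphic functions, and these functions reach every point of the curve. In his twenty-second problem Hilbert \cite{HIL} insisted on this last requirement, and asked for a uniformization of the relations among three or more variables (see also \cite{BER}). For algebraic relations the direct analogue of the classical theorem is expressed by the following notion.

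\begin{defi} A projective manifold $Z$ of dimension $N$ is uniformized by a domain $\Omega\subset\CC^N$ if there is a properly discontinuous group $\Gamma$ of biholomorphisms of $\Omega$ such that $\Omega/\Gamma$ is isomorphic to $Z$.
\end{defi}

As for curves, the group may have fixed points. The quotient is required to be the whole of $Z$. Hence $\Gamma$ is cocompact, and the coordinates of $\CC^N$ are multivalued functions on $Z$ with finite branching and no other singularities.

The main result which applies to all varieties is due to P. Griffiths \cite{GR}. He proved that every point of a projective manifold has a Zariski neighborhood whose universal covering is a bounded domain. This construction omits a divisor, whose points correspond to the boundary of the domain. J. E. Forn{\ae}ss and E. L. Stout \cite{FS} mapped a polydisc locally biholomorphically onto any connected complex manifold, but with no group acting transitively on the fibers. Compact quotients of domains have been known for special classes of varieties only, such as abelian varieties, Kodaira fibrations and the locally symmetric varieties characterized by S. T. Yau \cite{YAU} and C. Simpson \cite{SIM}. If a universal covering is required to be semialgebraic, then only the classical examples occur. This was conjectured by J. Koll\'ar and J. Pardon \cite{KP}, and a proof is given in the recent preprint \cite{OAI}.

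In this paper we solve the stable form of Hilbert's problem for all algebraic varieties. Namely we show that a cocompact uniformization always exists once a few independent variables are adjoined to the function field. Recall that a domain in $\CC^N$ is Runge if every holomorphic function on it is a locally uniform limit of polynomials.

\begin{theo} Let $X$ be an irreducible complex projective variety of dimension $n\geq 1$ and let $k=[n/2]+1$. There is a projective manifold $X'$ with a birational morphism $X'\to X$ such that
\[ X'\times\PP^k\cong\Omega/\Gamma . \]
Here $\Omega\subset\CC^{n+k}$ is a simply connected pseudoconvex Runge domain and $\Gamma$ is a properly discontinuous group of biholomorphisms of $\Omega$. A normal subgroup of finite index in $\Gamma$ acts freely.
\end{theo}

\begin{corr} With the same notation:

1) There is a $\Gamma$-invariant holomorphic map of $\Omega$ onto the whole of $X$. The field of all $\Gamma$-invariant meromorphic functions on $\Omega$ is the purely transcendental extension $\CC(X)(t_1,\dots,t_k)$.

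2) The variety $X$ is the image of a projective manifold whose universal covering is a domain in $\CC^{n+k}$.
\end{corr}

In many cases no birational modification is needed. For a single relation which defines a smooth projective hypersurface, one additional variable is enough.

\begin{theo}

1) If $X$ is any projective manifold of dimension $n=2$ or $3$, then $X\times\PP^2$ is uniformized by a pseudoconvex Runge domain in $\CC^{n+2}$.

2) If $X\subset\PP^{n+c}$ is a smooth complete intersection of dimension $n\geq 1$ and codimension $c\geq 1$, then $X\times\PP^c$ is uniformized by a pseudoconvex Runge domain in $\CC^{n+c}$. In particular $X\times\PP^1$ is uniformized for every smooth hypersurface $X$.
\end{theo}

The construction has three steps. First we choose a birational model on which the tangent bundle is stably a sum of line bundles. This is done in Appendix A by successive fibrations in curves. Next we take an infinite ramified Galois covering of this model which is a closed submanifold of a polydisc. The line bundles become trivial on it, while the ramification contributes nothing to the stable class of the tangent bundle. We obtain the following result, on which the rest is based.

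\begin{theo} Every irreducible complex projective variety $X$ of positive dimension has a resolution $X'\to X$ such that $X'$ is the quotient of a simply connected Stein manifold $M$ with trivial holomorphic tangent bundle by a properly discontinuous group.
\end{theo}

In the last step we apply the theorem of F. Forstneri\v{c} and E. F. Wold on Runge tubes \cite{FW}, which identifies $M\times\CC^k$ with a domain. The additional variables are then uniformized by elliptic functions.

Pulling a variety back along a finite map to a projective space in general position is a known way to enlarge its fundamental group. It was used by A. Sommese and A. Van de Ven \cite{SV} and by F. Campana \cite{CM}. Here we use it to control the tangent bundle of the covering. The first step rests on the toroidalization theorem of D. Abramovich and K. Karu \cite{AK}, \cite{ADK}. A related statement was proved by A. Vishik (\cite{VI}, Theorem 6.1): a given algebraic cycle class becomes a polynomial in divisor classes after blowing up. We need to treat the tangent bundle of the new model itself.

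We do not solve the problem without additional variables.

\medskip
\noindent{\bf Question} Is every projective variety of dimension $n$ birational to a manifold uniformized by a domain in $\CC^n$?
\medskip

In section 4 we deduce from Theorem 1.3 and a recent immersion theorem that the answer is positive if unramified domains with several sheets over $\CC^n$ are allowed. We also show that our coverings cannot in general be embedded in $\CC^n$. The domains of Theorem 1.1 contain entire curves, so unlike those of Griffiths they have no bounded realization. Finally we prove that the fundamental group of any projective manifold is a direct factor of a group which acts freely and cocompactly on a domain in $\CC^4$.

\section{The general construction}

\subsection{Projective spaces - the model case}

In this subsection we fix two classical uniformizations of a projective space. The first will be applied to a space containing the given variety, and the second to the additional variables.

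Let $\DD$ be the unit disc and let $C=\DD/\Pi$ be a smooth projective curve of genus $2$, where $\Pi=\pi_1(C)$. Denote by $\Lambda$ the group of all liftings to $\DD$ of the identity and of the hyperelliptic involution. It contains $\Pi$ with index $2$, and $\DD/\Lambda=\PP^1$.

Similarly let $E=\CC/\ZZ[i]$, and denote by $A$ the group of transformations $z\mapsto\pm z+a$ with $a\in\ZZ[i]$. Then $\CC/A=\PP^1$.

\begin{lemma} The groups $\Lambda_l=\Lambda^l\rtimes S_l$ and $A_l=A^l\rtimes S_l$ act properly discontinuously on $\DD^l$ and $\CC^l$ respectively, and both quotients are isomorphic to $\PP^l$. The subgroups $\Pi^l$ and $\ZZ[i]^l$ are normal, have finite index and act freely.
\end{lemma}

{\bf Proof} The two subgroups are the covering groups of $\DD^l\to C^l$ and $\CC^l\to E^l$. They are normal of index $2^l\,l!$, so the larger groups also act properly discontinuously. In both cases the quotient is $(\PP^1)^l/S_l=\PP^l$. $\Box$

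\medskip

Now let $P=\PP^{m_1}\times\dots\times\PP^{m_r}$. Put $m=\sum m_i$ and $G=\prod\Lambda_{m_i}$. We obtain maps
\[ q:\DD^m\longrightarrow C^m\stackrel{p}{\longrightarrow}P=\DD^m/G , \]
where $q$ denotes the composition. The first arrow is an unramified covering. The map $p$ is the quotient by the finite group $G/\Pi^m$, which acts faithfully on $C^m$. The points with a nontrivial stabilizer in $G$ are mapped onto a proper algebraic subset $B\subset P$.

\subsection{The construction for a subvariety}

Here we restrict the covering $q$ to a connected projective submanifold $X\subset P$ of dimension $n\geq 1$.

\begin{defi} We say that $X$ is in general position if $X\not\subset B$ and the map $p$ is transversal to $X$.
\end{defi}

\begin{lemma} A general translate of $X$ by the group $\prod PGL(m_i+1,\CC)$ is in general position.
\end{lemma}

{\bf Proof} The group is connected and acts transitively on $P$. Hence a general translate $hX$ is not contained in $B$. By Kleiman's transversality theorem \cite{KL} the scheme $p^{-1}(hX)$ is smooth of pure dimension $n$ for general $h$. Its tangent space at a point $y$ is the kernel of the map from $T_yC^m$ to the normal space of $hX$ at $p(y)$. These two spaces have dimensions $m$ and $m-n$, so the map is surjective. $\Box$

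\medskip

Translation does not change the isomorphism classes of the line bundles on $X$ which are restricted from $P$. From now on we assume that $X$ is in general position. Then $q^{-1}(X)$ is a closed complex submanifold of $\DD^m$. Denote by $M_0$ one of its connected components and by $G_0\subset G$ the stabilizer of $M_0$. Denote by $Y$ the image of $M_0$ in $C^m$. It is a connected component of the projective manifold $p^{-1}(X)$.

\begin{prop}

1) The manifold $M_0$ is Stein. The group $G_0$ acts on it faithfully and properly discontinuously, and $M_0/G_0\cong X$.

2) The normal bundle of $M_0$ in $\DD^m$ is $q^*N_{X/P}$.

3) Every vector bundle on $X$ which is restricted from $P$ becomes trivial on $M_0$.

4) There is an isomorphism of topological complex vector bundles
\[ TM_0\oplus\CC^m\cong q^*TX\oplus\CC^m . \]
\end{prop}

{\bf Proof} A closed submanifold of a polydisc is Stein. The action of $G_0$ is properly discontinuous because the action of $G$ is. The map $q^{-1}(X)\to X$ is the quotient by $G$, and hence it is open. Since $G$ permutes the components of $q^{-1}(X)$, their images are open sets which either coincide or are disjoint. As $X$ is connected, $M_0$ maps onto $X$. An element of $G$ which takes one point of $M_0$ into $M_0$ belongs to $G_0$. Therefore $M_0/G_0\to X$ is a holomorphic bijection of normal complex spaces, hence an isomorphism. The action is faithful since the points over $X-B$ have trivial stabilizers. This proves 1).

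Statement 2) follows from transversality. Statement 3) holds because every vector bundle on $\DD^m$ is trivial, in the topological as well as in the holomorphic category.

For 4) put $N=q^*N_{X/P}$. Exact sequences of vector bundles split topologically. Thus 2) and 3) give
\[ TM_0\oplus N\cong T\DD^m|_{M_0}\cong\CC^m,\qquad
   q^*TX\oplus N\cong q^*TP|_{M_0}\cong\CC^m . \]
Hence both sides of 4) are isomorphic to $TM_0\oplus N\oplus q^*TX$. $\Box$

\begin{rem} The map $M_0\to X$ is ramified, and its differential is not an isomorphism. The point of 4) is that the difference between the two tangent bundles is restricted from the contractible space $\DD^m$.
\end{rem}

We shall also need the universal covering $M$ of $M_0$. Denote by $\Gamma_X$ the group of all liftings to $M$ of the elements of $G_0$.

\begin{lemma} The manifold $M$ is Stein. The group $\Gamma_X$ acts properly discontinuously on $M$ with quotient $X$. It has a normal subgroup of finite index which acts freely with quotient $Y$.
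\end{lemma}

{\bf Proof} An unramified covering of a Stein manifold is Stein \cite{ST}. The map $M_0\to Y$ is an unramified Galois covering with group $G_0\cap\Pi^m$, which is normal of finite index in $G_0$. The liftings of its elements form the covering group of $M\to Y$. This is a normal subgroup of finite index in $\Gamma_X$ which acts freely and properly discontinuously. Therefore $\Gamma_X$ acts properly discontinuously, and $M/\Gamma_X=M_0/G_0=X$. $\Box$

\subsection{Embedding theorem}

This subsection contains the passage from a Stein manifold to a domain. We use the following results (see \cite{FO} for the first two).

\medskip

(a) (Andreotti and Frankel) A Stein manifold of dimension $n$ has the homotopy type of a CW complex of dimension at most $n$.

(b) (Grauert) A holomorphic vector bundle on a Stein manifold which is topologically trivial is holomorphically trivial.

(c) (Eliashberg and Gromov \cite{EG}, Sch\"urmann \cite{SCH}) A Stein manifold of dimension $n\geq 2$ has a proper holomorphic embedding in $\CC^{[3n/2]+1}$.

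(d) (Forstneri\v{c} and Wold \cite{FW}, Theorem 1.1) Let $V$ be a Stein manifold of dimension less than $N$, where $N\geq 2$, and let $\theta:V\to\CC^N$ be a holomorphic embedding. Assume that the polynomial hull of every compact subset of $\theta(V)$ is contained in $\theta(V)$. This holds in particular if $\theta$ is proper. Then the total space of the normal bundle of $\theta$ is biholomorphic to a Runge domain in $\CC^N$.

\medskip

It is essential for us that (d) embeds the whole normal bundle, and not only a neighborhood of its zero section. Its proof is based on the theory of Anders\'en and Lempert.

\begin{lemma} Let $V$ be a connected Stein manifold of dimension $n$, and let $F$ be a holomorphic vector bundle on $V$ of rank $s$ with $2s\geq n$. If $F\oplus\CC^a$ is topologically trivial for some $a$, then $F$ is holomorphically trivial.
\end{lemma}

{\bf Proof} Choose a unitary trivialization of $F\oplus\CC^a$. The summand $\CC^a$ defines a map from $V$ to the Stiefel manifold $U(s+a)/U(s)$ of orthonormal $a$-frames in $\CC^{s+a}$. The bundle $F$ is the pullback of the bundle of their orthogonal complements. This Stiefel manifold is $2s$-connected, so by (a) the map is homotopic to a constant. Hence $F$ is topologically trivial, and we apply (b). $\Box$

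\begin{theo} Let $V$ be a connected Stein manifold of dimension $n\geq 2$ with trivial tangent bundle, and let $k=[n/2]+1$. Then $V\times\CC^k$ is biholomorphic to a pseudoconvex Runge domain in $\CC^{n+k}$.
\end{theo}

{\bf Proof} We have $n+k=[3n/2]+1$, so by (c) we can embed $V$ properly in $\CC^{n+k}$. The normal bundle $F$ has rank $k$, and $F\oplus\CC^n\cong F\oplus TV$ is topologically trivial. Since $2k\geq n$, Lemma 2.4 shows that the total space of $F$ is $V\times\CC^k$. By (d) it is biholomorphic to a Runge domain. This domain is Stein and hence pseudoconvex. $\Box$

\section{Uniformization}

\subsection{Stably split varieties}

We now single out the property of $X$ which allows us to combine the two previous subsections.

\begin{defi} A projective manifold $X$ is stably split if there are algebraic line bundles $L_1,\dots,L_a$ and $L'_1,\dots,L'_b$ on $X$ and an isomorphism of topological complex vector bundles
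\[ TX\oplus L_1\oplus\dots\oplus L_a\cong L'_1\oplus\dots\oplus L'_b . \]
\end{defi}

\begin{prop} Let $X$ be a connected projective manifold of dimension $n\geq 1$. Assume that $X$ is stably split or that $n\leq 3$. Then there is an embedding $X\subset P$ in general position for which the holomorphic tangent bundles of $M_0$ and $M$ are trivial.
\end{prop}

{\bf Proof} Every line bundle on $X$ is the quotient of two very ample ones. Hence any finite set of line bundles lies in a subgroup of ${\rm Pic}(X)$ generated by very ample bundles $H_1,\dots,H_r$. The product of the corresponding embeddings is an embedding $X\subset P$ for which all the given bundles are restricted from $P$. By Lemma 2.2 we may assume that it is in general position. By Proposition 2.1, 3) the given bundles become trivial on $M_0$.

If $X$ is stably split, we apply this to the bundles $L_i$ and $L'_j$. Then $q^*TX\oplus\CC^a$ is topologically trivial. By Proposition 2.1, 4) so is $TM_0\oplus\CC^{m+a}$. Lemma 2.4 shows that $TM_0$ is holomorphically trivial.

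If $n\leq 3$, we apply it to the canonical bundle of $X$. Proposition 2.1, 4) gives
\[ c_1(TM_0)=q^*c_1(TX)=0\quad\mbox{in } H^2(M_0,\ZZ). \]
Thus the structure group of $TM_0$ reduces to $SU(n)$. The space $BSU(n)$ is $3$-connected, so $TM_0$ is trivial by (a) and (b).

In both cases $TM$ is the pullback of $TM_0$. $\Box$

\begin{theo} Let $X$ be as in Proposition 3.1 and let $k=[n/2]+1$. Then $X\times\PP^k$ is uniformized by a simply connected pseudoconvex Runge domain $\Omega\subset\CC^{n+k}$. The uniformizing group has a normal subgroup of finite index which acts freely with quotient $Y\times E^k$.
\end{theo}

{\bf Proof} Take the manifold $M$ of Proposition 3.1. If $n\geq 2$, Theorem 2.1 gives a biholomorphism $\Phi$ of $M\times\CC^k$ onto a pseudoconvex Runge domain $\Omega$. If $n=1$, then $Y$ is a curve with a nonconstant map to $C$. Hence $M$ is a disc and we take $\Omega=\DD\times\CC$. In both cases $\Omega$ is simply connected.

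By Lemmas 2.1 and 2.3 the group $\Gamma_X\times A_k$ acts properly discontinuously on $M\times\CC^k$, and
\[ (M\times\CC^k)/(\Gamma_X\times A_k)=X\times\PP^k . \]
The subgroup $\pi_1(Y)\times\ZZ[i]^k$ is normal of finite index and acts freely with quotient $Y\times E^k$. It remains to put $\Gamma=\Phi(\Gamma_X\times A_k)\Phi^{-1}$. $\Box$

\medskip

{\bf Proof of Theorem 1.2} Part 1) is Theorem 3.1 for $n=2,3$, where $k=2$.

For part 2) take $P=\PP^{n+c}$ and put $X$ in general position. The bundle $N_{X/P}=\bigoplus\OO(d_i)|_X$ is restricted from $P$. By Proposition 2.1, 2) and 3), the normal bundle of $M_0$ in $\DD^{n+c}\subset\CC^{n+c}$ is holomorphically trivial.

Let us check that this embedding satisfies the hypothesis of (d). A compact set $K\subset M_0$ lies in a smaller closed polydisc, and so does its polynomial hull $\widehat K$. A holomorphic function on $\DD^{n+c}$ is a uniform limit of polynomials on this smaller polydisc. Therefore every holomorphic function on $\DD^{n+c}$ which vanishes on $M_0$ vanishes on $\widehat K$. By Cartan's theorem $M_0$ is the set of common zeros of these functions. Thus $\widehat K\subset M_0$.

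By (d) the Stein manifold $M_0\times\CC^c$ is biholomorphic to a Runge domain in $\CC^{n+c}$. Its quotient by $G_0\times A_c$ is $X\times\PP^c$. $\Box$

\subsection{Arbitrary varieties}

By Theorem 5.1 (Appendix A), for every irreducible projective variety $X$ there is a birational morphism $X'\to X$ from a stably split projective manifold. We can now finish the proofs of the main results.

\medskip

{\bf Proof of Theorems 1.1 and 1.3} Theorem 1.3 follows from Proposition 3.1 and Lemma 2.3 applied to $X'$. Theorem 1.1 follows from Theorem 3.1 applied to $X'$. $\Box$

\medskip

{\bf Proof of Corollary 1.1} The composition $\Omega\to X'\times\PP^k\to X$ is holomorphic, $\Gamma$-invariant and surjective.

Let $f$ be a $\Gamma$-invariant meromorphic function. Near a point of $\Omega$ write $f=u/v$ with $u,v$ holomorphic. Multiplying both by the conjugates of $v$ under the finite stabilizer of the point, we make $v$ invariant under this stabilizer. Then $u$ is invariant too. So $f$ descends to a meromorphic function on the projective manifold $X'\times\PP^k$, that is, to a rational function. Conversely every rational function lifts to $\Omega$. This proves 1).

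For 2) take the projective manifold $Y\times E^k$ of Theorem 3.1 for $X'$. It maps onto $X$ and its universal covering is $\Omega$. $\Box$

\begin{rem} For a smooth $X$ of any dimension one can avoid both the modification and Appendix A at the cost of more variables. Let $F\to X$ be the bundle of complete flags in $TX$. The pullback of $TX$ and the relative tangent bundle of $F$ are successive extensions of line bundles, so $F$ is stably split. By Theorem 3.1 the manifold $F\times\PP^l$ is uniformized, where $l=[\dim F/2]+1$. It is a Zariski locally trivial bundle over $X$ itself with a rational homogeneous fiber.
\end{rem}

\section{Some remarks on Hilbert's problem}

\subsection{The case of $n$ variables}

In this subsection we discuss what the construction gives without additional variables. Recall that an unramified Riemann domain over $\CC^n$ is a connected complex manifold with a locally biholomorphic map to $\CC^n$. Theorem 1.1 of the recent preprint \cite{IMM} states that every Stein manifold of dimension $n$ with trivial holomorphic tangent bundle has such a map. Together with our Theorem 1.3 it gives the following statement. No other result of this paper depends on \cite{IMM}.

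\begin{corr} Every irreducible projective variety of dimension $n\geq 1$ has a resolution which is the quotient of a simply connected Stein unramified Riemann domain over $\CC^n$ by a properly discontinuous group. For a projective manifold of dimension at most $3$ no modification is needed.
\end{corr}

For the manifolds we have constructed, the sheets of this Riemann domain cannot in general be separated.

\begin{prop} Let $X\subset P=\PP^3$ be a smooth surface of degree $d\geq 2$ in general position. Then no unramified covering of $Y$ is diffeomorphic to an open subset of $\CC^2$, although $Y\times E$ has an unramified Galois covering which is a domain in $\CC^3$.
\end{prop}

{\bf Proof} The covering in the second assertion is $M_0\times\CC$ (see the proof of Theorem 1.2).

For the first assertion consider the set $U$ of smooth surfaces of degree $d$ in general position. It is a nonempty Zariski open subset of the linear system, so it is connected and dense. The preimages in $C^3$ of the members of $U$ are smooth ample divisors, and hence are connected. By Ehresmann's theorem they are all diffeomorphic to $Y$.

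Take a surface of degree $d$ with an ordinary double point $x\notin B$, and a small ball around $x$ disjoint from $B$. A nearby member of $U$ is given near $x$ by an equation $z_1^2+z_2^2+z_3^2=\epsilon$ with $\epsilon\neq 0$. Thus it contains, inside the ball, a vanishing sphere with self-intersection $-2$. This sphere lifts to the preimage of the surface in $C^3$. Therefore $Y$ contains an embedded sphere with self-intersection $-2$, and so does every unramified covering of $Y$. But the intersection form of an open subset of $\CC^2$ is zero. $\Box$

\medskip

Thus a positive answer to the Question of the introduction would need ramified coverings of a different kind.

\subsection{Fundamental groups}

The same construction shows that the groups which act cocompactly on domains are as complicated as the fundamental groups of arbitrary projective manifolds. This happens already in a fixed dimension.

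\begin{theo} Let $H$ be the fundamental group of a projective manifold. Then for some $m$ the group $H\times\Pi^m\times\ZZ^4$ acts holomorphically, freely and properly discontinuously on a pseudoconvex Runge domain in $\CC^4$, with a projective quotient.
\end{theo}

{\bf Proof} Let $H=\pi_1(Z)$. Take a smooth surface $X$ which is a complete intersection of sufficiently ample hypersurfaces in $Z\times\PP^3$. Then $\pi_1(X)=H$ by the Lefschetz theorem, and $K_X$ is very ample by adjunction. Embed $X$ in $P=\PP^m$ by the canonical system and put it in general position. As in the proof of Proposition 3.1, the bundle $TM_0$ is trivial.

We use the connectedness theorem of Fulton, Hansen and Deligne (\cite{FL}, section 3). It says that if $W$ is a connected projective manifold and $f:W\to\PP^m\times\PP^m$ is a morphism with $\dim f(W)>m$, then the preimage of the diagonal is connected and its fundamental group maps onto $\pi_1(W)$.

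Take $W=X\times C^m$, and let $f$ be the product of the inclusion and $p$. The image has dimension $m+2$, and the preimage of the diagonal is $p^{-1}(X)$. Hence $Y=p^{-1}(X)$, and $\pi_1(Y)$ maps onto $H\times\Pi^m$. The corresponding Galois covering $V$ of $Y$ is an unramified covering of $M_0$. Therefore it is a Stein surface with trivial tangent bundle. By Theorem 2.1 the product $V\times\CC^2$ is a pseudoconvex Runge domain in $\CC^4$. It is a Galois covering of $Y\times E^2$ with group $H\times\Pi^m\times\ZZ^4$. $\Box$

\begin{rem} We can take for $H$ the nonresidually finite groups of D. Toledo \cite{TOL}, or the infinite groups without nontrivial finite quotients recently constructed by W. Hu and P. Wu \cite{HW}.
\end{rem}

\section{Appendix A - Tangent bundles of birational models}

Here we prove the algebraic result used in subsection 3.2.

\begin{theo} For every irreducible complex projective variety $X$ of positive dimension there is a birational morphism $X'\to X$ from a stably split projective manifold.
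\end{theo}

As in the method of alterations of A. J. de Jong \cite{DJ}, we fiber $X$ in curves and use induction on the dimension. By a pair $(V,D)$ we mean a connected projective manifold with a simple normal crossing divisor. We regard it as a fine saturated log scheme, whose sheaf of differentials is $\Omega^1_V(\log D)$. The following known facts will be used.

\medskip

(i) (\cite{AK}, Theorem 2.1; \cite{ADK}, Theorem 1.1) Let $X\to S$ be a surjective morphism of irreducible projective varieties and let $Z\subset X$ be a proper closed subset. There are pairs $(X_1,D_1)$ and $(S_1,R_1)$, birational morphisms $X_1\to X$ and $S_1\to S$, and a compatible toroidal morphism $(X_1,D_1)\to(S_1,R_1)$, such that $D_1$ contains the preimage of $Z$. In characteristic zero a toroidal morphism is log smooth (\cite{K1}, 3.5).

(ii) Log smoothness is preserved by composition and by base change in the category of fine saturated log schemes. A fiber product in this category is finite over the ordinary fiber product (see \cite{OG}).

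(iii) A fine saturated log scheme which is log smooth over $\CC$ is normal, and the open set where its log structure is trivial is dense. It has a projective log \'etale modification, isomorphic over this open set, which is a smooth variety with the log structure of a normal crossing divisor (\cite{K2}, \cite{NI}). After blowing up strata we may assume that the crossings are simple.

(iv) If $g:(V,D)\to(S,R)$ is a log smooth morphism of pairs, then $g^*\Omega^1_S(\log R)$ is a subbundle of $\Omega^1_V(\log D)$ (\cite{K1}, 3.12).

\begin{lemma} Let $X$ be an irreducible projective variety of dimension $n\geq 1$ and let $Z\subset X$ be a proper closed subset. There are a pair $(X',D)$ and a birational morphism $X'\to X$ with the following properties:

1) The divisor $D$ contains the preimage of $Z$.

2) The bundle $\Omega^1_{X'}(\log D)$ is a successive extension of line bundles.
\end{lemma}

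{\bf Proof} For $n=1$ take the normalization. Let $n\geq 2$. Replacing $X$ by the graph of a dominant rational map to $S=\PP^{n-1}$, and $Z$ by its preimage, we may assume that there is a surjective morphism $X\to S$. By (i) we obtain a log smooth morphism
\[ (X_1,D_1)\to(S_1,R_1). \]

Apply the induction hypothesis to $S_1$ and its closed subset $R_1$. We get a pair $(S_2,R_2)$ and a birational morphism $S_2\to S_1$ such that $\Omega^1_{S_2}(\log R_2)$ is a successive extension of line bundles. Since $R_2$ contains the preimage of $R_1$, this is a morphism of log schemes. Let $W$ be the fine saturated fiber product of $(X_1,D_1)$ and $(S_2,R_2)$ over $(S_1,R_1)$. By (ii) it is projective and log smooth over $(S_2,R_2)$, and hence log smooth over $\CC$.

We claim that $W$ is irreducible and that $W\to X_1$ is birational. The log structure of $W$ is trivial exactly on
\[ W^0=(X_1-D_1)\times_{S_1}(S_2-R_2), \]
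which is dense in $W$ by (iii). The morphism $W^0\to S_2-R_2$ is smooth, so every component of $W^0$ dominates $S_2$. Its generic fiber coincides with the generic fiber of $X_1-D_1\to S_1$, because $S_2\to S_1$ is birational. The latter fiber is an integral scheme with function field $\CC(X)$. This proves the claim.

Let $(X',D)\to W$ be the modification given by (iii). The set $X'-D$ maps into $W^0$, so $D$ contains the preimage of $D_1$ and hence that of $Z$. The composition $g:(X',D)\to(S_2,R_2)$ is log smooth. By (iv) there is an exact sequence of vector bundles
\[ 0\to g^*\Omega^1_{S_2}(\log R_2)\to\Omega^1_{X'}(\log D)\to L\to 0 , \]
where $L$ has rank $n-(n-1)=1$. The first term is a successive extension of line bundles, and therefore so is the middle one. $\Box$

\medskip

{\bf Proof of Theorem 5.1} Take the pair $(X',D)$ of Lemma 5.1 for $Z=\emptyset$. Let $L_1,\dots,L_n$ be the successive quotients of $\Omega^1_{X'}(\log D)$, and let $\Delta_1,\dots,\Delta_s$ be the components of $D$. We have exact sequences
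\[ 0\to\Omega^1_{X'}\to\Omega^1_{X'}(\log D)\to\bigoplus_{i=1}^s\OO_{\Delta_i}\to 0 , \]
\[ 0\to\OO(-\Delta_i)\to\OO\to\OO_{\Delta_i}\to 0 . \]
On a projective manifold the Grothendieck groups of coherent sheaves and of vector bundles coincide. In this group we obtain
\[ [\Omega^1_{X'}]+s[\OO]=\sum_{j=1}^n[L_j]+\sum_{i=1}^s[\OO(-\Delta_i)] . \]
The same equality then holds in the topological $K$-group of the compact space $X'$. This means that the corresponding bundles become topologically isomorphic after adding a trivial bundle of some rank $a$. Passing to the dual bundles we find
\[ TX'\oplus\CC^{s+a}\cong\bigoplus_{j=1}^nL_j^{-1}\oplus\bigoplus_{i=1}^s\OO(\Delta_i)\oplus\CC^a . \]
Hence $X'$ is stably split. $\Box$

\end{document}
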